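\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{cite}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Rh}{\widehat{\mathbb{R}}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\QS}{\operatorname{QS}}

\title{\Large\bf Simultaneous quasiconformal extension and the Helly property of Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that pairwise intersecting balls in the Teichm\"uller space of an arbitrary Fuchsian group, the universal Teichm\"uller space included, acquire a common point when their radii are increased by numbers $\delta_i\ge0$ with $\sum(1+e^{2\delta_i})^{-1}\le1$. This condition is sharp. In particular, the best universal increment for $n$ balls is $\frac12\log(n-1)$. In finite real dimension $D$, the increment $\frac12\log D$ suffices for any number of balls. Thus the Teichm\"uller metric itself is coarsely injective, and along suitable paths it satisfies Busemann's convexity inequality up to an additive constant. We apply these results to simultaneous quasiconformal extension and to the CMO-Teichm\"uller space.
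\end{abstract}

\section{Introduction}

Throughout, $\mathbb H$ is the upper half plane, $\Rh$ is its boundary in the Riemann sphere $\Ch$, and $\mathbb D$ is the unit disk. We write $K[f]$ for the maximal dilatation of a quasiconformal (q.c.) mapping $f$. Let $\Gamma$ be a Fuchsian group, which may be trivial, infinitely generated, or have torsion. A q.c. self-map $f$ of $\mathbb H$ is \emph{compatible} if $f\Gamma f^{-1}$ is Fuchsian. The set of boundary values of compatible maps is denoted by $\QS(\Gamma)$, and its quotient by post-composition with M\"obius transformations is the Teichm\"uller space $T(\Gamma)$. The trivial group gives the universal Teichm\"uller space.

The boundary correspondence problem asks what the boundary values of a q.c. mapping say about its dilatation. Beurling and Ahlfors \cite{BA} showed that bounded dilatation corresponds to quasisymmetry. There are analogous theorems for symmetric homeomorphisms \cite{GS} and in the BMO theory \cite{FKP,SW}. Recently Liu and Shen \cite{LS} showed that strongly vanishing Carleson measures correspond to the group $\operatorname{SS}_0(\mathbb R)$ of strongly quasisymmetric $h$ with $\log h'\in\operatorname{CMO}(\mathbb R)$, and so obtained a conformally invariant subspace $T_c(\mathbb R)$ of the universal Teichm\"uller space.

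The quantitative side of the problem is expressed by the Teichm\"uller metric
\[
d(h_1,h_2)=\tfrac12\log K(h_1,h_2),\qquad K(h_1,h_2)\doteq\min K[f_2\circ f_1^{-1}],
\]
where $f_1,f_2$ run over the compatible extensions of $h_1,h_2$. Here we consider several boundary maps at once. The extremal extensions for different pairs need not fit together, and no q.c. extension operator respects composition \cite{EM}. Given $h_i\in\QS(\Gamma)$ and $K_i\ge1$, when is there one $h$ with $K(h,h_i)\le K_i$ for all $i$? An obvious necessary condition is $K(h_i,h_j)\le K_iK_j$, which says that the corresponding balls intersect pairwise.

This is a question about curvature. A metric space is \emph{coarsely injective}, or has the \emph{coarse Helly property}, if there is $\delta\ge0$ such that the closed balls $B(x_i,r_i+\delta)$ have a common point whenever $d(x_i,x_j)\le r_i+r_j$ for all $i,j$. This is a strong large-scale form of nonpositive curvature \cite{La,HHP}.

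The search for such a property of the Teichm\"uller metric goes back to Kravetz \cite{Kr}, whose claim of negative curvature in the sense of Busemann was disproved by Masur \cite{Ma1}. In general the metric is not Gromov hyperbolic \cite{MW}, its balls are not convex \cite{FR}, and geodesics with nearby endpoints need not stay close \cite{Ra}. On the positive side, in finite dimensions balls are quasi-convex \cite{LR}, there are coarse medians \cite{Bo} and a bicombing by quasi-geodesics \cite{DMS}. The closest earlier result is due to Haettel, Hoda and Petyt \cite{HHP}: a finite-dimensional Teichm\"uller space is \emph{quasi-isometric} to a coarsely injective space. This does not decide the question for the Teichm\"uller metric. For example, the plane is coarsely injective in the maximum norm but not in the Euclidean norm. Moreover, the constants in these works depend on the topology of the surface, and the results do not apply in infinite dimensions.

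Our main result holds for every Fuchsian group, with constants that do not depend on the group.

\begin{thm}\label{1.1}
Let $(h_i)$ be a finite or countable family in $\QS(\Gamma)$, and let $K_i\ge1$ satisfy $K(h_i,h_j)\le K_iK_j$ for all $i,j$. If $\Lambda_i\ge1$ and
\begin{equation}\label{sum}
\sum_i\frac1{1+\Lambda_i}\le1,
\end{equation}
then there is $h\in\QS(\Gamma)$ with $K(h,h_i)\le\Lambda_iK_i$ for all $i$.

In particular, $n\ge2$ pairwise intersecting closed balls in $T(\Gamma)$ have a common point after their radii are increased by $\frac12\log(n-1)$.
\end{thm}

Condition \eqref{sum} cannot be weakened. Let $T_{g,p}$ be the Teichm\"uller space of surfaces of genus $g$ with $p$ punctures.

\begin{thm}\label{1.2}
Let $n\ge3$ and $g\ge n(n-1)/2$. If $\Lambda_1,\dots,\Lambda_n\ge1$ violate \eqref{sum}, then there are $X_1,\dots,X_n\in T_{g,0}$ and $r>0$ such that $d(X_i,X_j)\le2r$ for all $i,j$, while the balls $B(X_i,r+\frac12\log\Lambda_i)$ have no common point.
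\end{thm}

In finite dimensions the number of balls is irrelevant.

\begin{thm}\label{1.3}
Let $D=6g-6+2p>0$. The Teichm\"uller metric on $T_{g,p}$ is coarsely injective with constant $\delta=\frac12\log D$. For $p=0$ and $g\ge3$, no constant smaller than $\frac14\log(g/2)$ is possible.
\end{thm}

We give three consequences. Any two quasisymmetric homeomorphisms have extensions $f_1,f_2$ such that $f_1$, $f_2$ and $f_2\circ f_1^{-1}$ are all extremal up to the factor $4$ (Corollary \ref{6.1}). For finite families, Theorem \ref{1.1} holds inside $T_c(\mathbb R)$ with an arbitrarily small loss (Corollary \ref{6.2}). Finally, Busemann's convexity inequality holds in $T_{g,p}$ up to the additive constant $\log D$, along paths that are geodesics up to the same constant (Corollary \ref{6.3}).

Section 2 collects the facts we need about measured foliations. In section 3 we pass continuously from weighted systems of curves to conformal structures, and from conformal structures back to weighted systems of curves. In section 4 a fixed point of the composite map yields the common point of the balls. Section 5 proves sharpness, and section 6 contains the corollaries.

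\section{Basic facts and definitions}

Let $S$ be obtained from a closed oriented surface $\overline S$ of genus $g$ by removing $p$ points, with $D=6g-6+2p>0$. The space $T(S)=T_{g,p}$ is homeomorphic to $\mathbb R^D$, and its closed balls are compact.

Let $\MF$ be the space of measured foliations on $S$, including $0$. A \emph{weighted curve} is a positive multiple of the isotopy class of an essential, non-peripheral simple closed curve. Weighted curves are dense in $\MF$. The geometric intersection number extends to a continuous symmetric function $I$ on $\MF\times\MF$, homogeneous in each variable, with $I(\alpha,\alpha)=0$. We call $\alpha\ne0$ \emph{uniquely ergodic} if $I(\alpha,\beta)=0$ only when $\beta$ is a multiple of $\alpha$. Such foliations are dense as well. See \cite{FLP,Ma2}.

For $X\in T(S)$, let $Q(X)$ be the space of integrable holomorphic quadratic differentials on $X$. Let $F(q)$ be the horizontal foliation of $q$, with transverse measure $|\operatorname{Im}\sqrt q|$. The map $F:Q(X)\to\MF$ is a homeomorphism \cite{HM,Ke,Ga}. Put
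\[
\|F(q)\|_X\doteq\Big(\int_X|q|\Big)^{1/2}.
\]
Then $\|\alpha\|_X^2$ is the extremal length of $\alpha$ on $X$, and $\{\|\alpha\|_X\le1\}$ is compact. For a simple closed curve $\gamma$, the number $\|\gamma\|_X^2$ is at most the ratio of circumference to height of any conformally embedded flat cylinder with core $\gamma$. We have $I(F(q),F(-q))=\int_X|q|$, and the inequalities of Minsky and Kerckhoff (see \cite{GM,Min,Ke}):
\begin{equation}\label{MK}
I(\alpha,\beta)\le\|\alpha\|_X\|\beta\|_X,\qquad \|\alpha\|_Y\le e^{d(X,Y)}\|\alpha\|_X .
\end{equation}
In particular $\|\alpha\|_X$ is jointly continuous in $\alpha$ and $X$.

By Teichm\"uller's theorem (see \cite{Ga}), for $Y\ne X$ there is a unique $q=q_X(Y)\in Q(X)$ with $\int_X|q|=1$ such that $Y$ is obtained from $X$ by stretching the horizontal direction of $q$ by $e^{d(X,Y)}$ and shrinking the vertical direction by the same factor. The map $q_X$ is continuous on $T(S)\setminus\{X\}$, and
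\begin{equation}\label{stretch}
\|F(-q)\|_Y=e^{-d(X,Y)}.
\end{equation}
From \eqref{MK} and \eqref{stretch} we obtain a known form of Kerckhoff's formula:
\begin{equation}\label{dist}
e^{d(X,Y)}=\max\{I(\alpha,\beta):\|\alpha\|_X\le1,\ \|\beta\|_Y\le1\}.
\end{equation}

\section{Systems of curves and conformal structures}

Thurston \cite{Th} built flat surfaces from two systems of curves by placing a rectangle at each crossing. The first lemma is a smooth version of this idea for any number of curves. Its essential feature is continuity in the weights, including where weights vanish.

\begin{lem}\label{3.1}
Let $c_1,\dots,c_N$ be weighted curves, repetitions being allowed, and let $\varepsilon>0$. There is a continuous map $Z:[0,1]^N\to T(S)$ such that, for every $s\in[0,1]^N$, every $P\subset\{1,\dots,N\}$ and every $\beta\in\MF$ with $\|\beta\|_{Z(s)}=1$,
\begin{equation}\label{key}
\Big(\sum_{k\in P}s_kI(c_k,\beta)\Big)^2\le
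\sum_{k\in P,\ l\notin P}s_ks_lI(c_k,c_l)+2\sum_{k,l\in P}s_ks_lI(c_k,c_l)+\varepsilon .
\end{equation}
\end{lem}

\begin{proof}
Write $c_k=a_k\gamma_k$. Choose smooth representatives $\gamma_k$ that are pairwise transverse, realize their intersection numbers, and have no triple point. To do so, take the geodesic representatives in a complete hyperbolic metric. Replace them one at a time by nearby equidistant curves that avoid the earlier crossings and the earlier parallel copies.

Let $v_k$ be the signed distance to $\gamma_k$, and let $A_k=\{|v_k|<\eta\}$. For small $\eta$ the sets $A_k$ are annuli and no point lies in three of them. Moreover, for $k\ne l$ the set $A_k\cap A_l$ has one component for each crossing, and $(v_k,v_l)$ maps this component diffeomorphically onto $(-\eta,\eta)^2$.

Take a smooth $\psi\ge0$ with compact support in $(-\eta,\eta)$ and integral $1$. The forms $\theta_k=a_k\psi(v_k)\,dv_k$, extended by zero, are smooth on $\overline S$, and
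\begin{equation}\label{wedge}
\int_S|\theta_k\wedge\theta_l|=I(c_k,c_l).
\end{equation}
Fix a smooth Riemannian metric $\sigma$ on $\overline S$, with area element $dA$. For $0<\kappa<1$ define
\[
\sigma_s\doteq\sum_{k=1}^Ns_k^2\,\theta_k\otimes\theta_k+\kappa^2\sigma .
\]
Let $Z(s)$ be the conformal class of $\sigma_s$ on $S$. These metrics are uniformly positive definite and depend continuously on $s$ in the uniform norm, so $Z$ is continuous.

Let $|\cdot|_s$ and $dA_s$ be the norm and the area element of $\sigma_s$. Since $s_k^2\theta_k\otimes\theta_k\le\sigma_s$, we have $s_k|\theta_k|_s\le\chi_{A_k}$. Expanding the determinant of $\sigma_s$ by the Cauchy--Binet formula and taking square roots gives
\begin{equation}\label{area}
dA_s\le\sum_{k<l}s_ks_l|\theta_k\wedge\theta_l|+C\kappa\,dA,
\end{equation}
with $C$ independent of $s$ and $\kappa$.

Now let $\beta=F(q)$ with $q\in Q(Z(s))$. Write $|q|=\rho^2dA_s$, so that $\int\rho^2dA_s=1$. Each level curve of $v_k$ in $A_k$ is isotopic to $\gamma_k$, so its length in the metric $|q|^{1/2}$ is at least $I(\gamma_k,\beta)$. By the coarea formula,
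\[
s_kI(c_k,\beta)\le\int_S\rho\,s_k|\theta_k|_s\,dA_s\le\int_{A_k}\rho\,dA_s .
\]
Sum over $k\in P$ and apply the Cauchy--Schwarz inequality. The left side of \eqref{key} is then at most $\int m^2dA_s$, where $m=\sum_{k\in P}\chi_{A_k}\le2$.

On $A_k\cap A_l$ the function $m^2$ equals $0$, $1$ or $4$, according as none, one or both of $k,l$ lie in $P$. Hence \eqref{wedge} and \eqref{area} give \eqref{key} with $4C\kappa\int dA$ in place of $\varepsilon$. It remains to take $\kappa$ small.
\end{proof}

The second lemma goes in the opposite direction. It detects the distance from a fixed point $X$ by curves that are almost disjoint from each other. This is where the uniqueness in Teichm\"uller's theorem is used.

\begin{lem}\label{3.2}
Let $X\in T(S)$ and $0<\varepsilon<1$. There are finitely many weighted curves $c_k$ with $\|c_k\|_X=1$, and continuous functions $p_k\ge0$ on $T(S)\setminus\{X\}$ with $\sum p_k=1$, that have the following property. For each $Y\ne X$ there is $\beta\in\MF$ with $\|\beta\|_Y=1$ such that
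\[
I(c_k,\beta)\ge(1-\varepsilon)e^{d(X,Y)}\quad\text{and}\quad I(c_k,c_l)\le\varepsilon
\]
whenever $p_k(Y)>0$ and $p_l(Y)>0$.
\end{lem}

\begin{proof}
Fix a metric on the compact set $\Sigma=\{\|\alpha\|_X=1\}$. By uniform continuity there is $\eta>0$ such that $I$ changes by at most $\varepsilon$ on $\Sigma\times\Sigma$ when each argument moves by less than $\eta$. Cover $\Sigma$ by finitely many open balls of radius $\eta$ centered at weighted curves $c_k$, and let $(\phi_k)$ be a subordinate partition of unity.

With $q=q_X(Y)$, put
\[
p_k(Y)=\phi_k(F(q)),\qquad \beta=e^{d(X,Y)}F(-q).
\]
Then $\|\beta\|_Y=1$ by \eqref{stretch}. Both $F(q)$ and $F(-q)$ lie in $\Sigma$, so the two inequalities follow from $I(F(q),F(-q))=1$ and $I(F(q),F(q))=0$.
\end{proof}

\section{The intersection theorem}

We first treat surfaces of finite type, in a form that covers both Theorem \ref{1.1} and Theorem \ref{1.3}.

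\begin{prop}\label{4.1}
Let $X_1,\dots,X_n\in T(S)$ and $r_i\ge0$ satisfy $d(X_i,X_j)\le r_i+r_j$. Let $\Lambda_i\ge1$ and $0<w_i\le1$ satisfy
\begin{equation}\label{weights}
\sum_{j\in J}w_j\le\Lambda_iw_i
\end{equation}
for every $i$ and every set $J$ of at most $D$ indices with $i\notin J$. Then the balls $B(X_i,r_i+\frac12\log\Lambda_i)$ have a common point.
\end{prop}

\begin{proof}
Suppose not. Since closed balls are compact, there is $\lambda>1$ such that the open sets
\[
U_i=\big\{Y\in T(S):e^{2(d(X_i,Y)-r_i)}>\lambda\Lambda_i\big\}
\]
cover $T(S)$. Note that $X_i\notin U_i$. The covering dimension of $T(S)$ is $D$. Hence there are continuous functions $t_i\ge0$ with $\sum t_i=1$, such that $t_i$ vanishes outside $U_i$ and at most $D+1$ of them are nonzero at any point.

Let $0<\varepsilon<1$. Apply Lemma \ref{3.2} to each $X_i$, and index the resulting curves $c_k$ and functions $p_k$ by disjoint sets $P_i$ with union $\{1,\dots,N\}$. Define $\Phi:T(S)\to[0,1]^N$ by
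\[
\Phi_k(Y)=w_ie^{-r_i}t_i(Y)p_k(Y),\qquad k\in P_i,
\]
with $\Phi_k(X_i)=0$. This map is continuous, because $p_k$ is bounded and $t_i(X_i)=0$.

Let $Z$ be given by Lemma \ref{3.1} for $c_1,\dots,c_N$ and $\varepsilon$. By Brouwer's theorem, $\Phi\circ Z$ has a fixed point $s\in[0,1]^N$. Put $Y=Z(s)$, so that $s=\Phi(Y)$, and write $t_j=t_j(Y)$. Choose $i$ with $t_i$ maximal. Then $t_i\ge1/n$ and $Y\in U_i$.

We apply \eqref{key} with $P=P_i$ and with the foliation $\beta$ that Lemma \ref{3.2} gives for $X_i$ and $Y$. Since $Y\in U_i$,
\[
\Big(\sum_{k\in P_i}s_kI(c_k,\beta)\Big)^2\ge(1-\varepsilon)^2w_i^2t_i^2e^{2(d(X_i,Y)-r_i)}\ge(1-\varepsilon)^2\lambda\Lambda_iw_i^2t_i^2 .
\]
For $k\in P_i$ and $l\in P_j$, formula \eqref{dist} gives $I(c_k,c_l)\le e^{r_i+r_j}$. At most $D$ indices $j\ne i$ have $t_j>0$, and $t_j\le t_i$ for all $j$. Thus by \eqref{weights},
\[
\sum_{k\in P_i,\ l\notin P_i}s_ks_lI(c_k,c_l)\le w_it_i\sum_{j\ne i}w_jt_j\le\Lambda_iw_i^2t_i^2 .
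\]
Finally, $\sum_{k,l\in P_i}s_ks_lI(c_k,c_l)\le\varepsilon$ by Lemma \ref{3.2}. Substituting these three estimates in \eqref{key} and dividing by $\Lambda_iw_i^2t_i^2$, we get
\[
(1-\varepsilon)^2\lambda\le1+\frac{3n^2\varepsilon}{\min_jw_j^2}.
\]
Since $\lambda>1$ does not depend on $\varepsilon$, this is false for small $\varepsilon$.
\end{proof}

Under \eqref{sum}, the numbers $w_i=(1+\Lambda_i)^{-1}$ satisfy
\[
\sum_{j\ne i}w_j\le1-w_i=\Lambda_iw_i .
\]
So \eqref{weights} holds whatever $D$ is, and we can pass to arbitrary groups by approximation. The common point found above need not respect a reflection of the surface. We therefore work on the whole sphere and return to $\mathbb H$ by a Riemann mapping at the end.

\begin{proof}[Proof of Theorem \ref{1.1}]
Index the family by $1,2,\dots$, and normalize each $h_i$ to fix $0,1,\infty$. Choose compatible extensions $f_i$, and extend them to $\Ch$ by reflection. Put $r_i=\frac12\log K_i$.

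Write $\Gamma$ as an increasing union of finitely generated subgroups $\Gamma_m$. Let $x_1,x_2,\dots$ be a dense sequence in $\Rh$ that begins with $0,1,\infty$. For $m\ge3$, let $E_m$ consist of the limit set of $\Gamma_m$, its elliptic fixed points in $\Ch$, and the $\Gamma_m$-orbits of $x_1,\dots,x_m$. This is a closed invariant set of zero area. Put $\Omega_m=\Ch\setminus E_m$. As $\Gamma_m$ is finitely generated, $R_m=\Omega_m/\Gamma_m$ consists of one or two hyperbolic Riemann surfaces of finite type. The map $f_i$ induces a q.c. map
\[
\hat f_i:R_m\longrightarrow X_i\doteq f_i(\Omega_m)/f_i\Gamma_mf_i^{-1},
\]
and so a point of the Teichm\"uller space of each component of $R_m$.

These points do not depend on the choice of $f_i$. Indeed, another choice has the form $f_i\circ\psi$, where $\psi$ commutes with $\Gamma$ and is the identity on $\Rh$. Following Earle and McMullen \cite{EMc}, let $u_t$ be the normalized q.c. self-map of $\mathbb H$ with complex dilatation $t\mu_\psi$, and let $e_t$ be the Douady--Earle extension \cite{DE} of its boundary values. Then $e_t^{-1}\circ u_t$, $0\le t\le1$, is an isotopy from the identity to $\psi$ through maps that commute with $\Gamma$ and fix $\Rh$ pointwise. After reflection it fixes $E_m$ pointwise and descends to $R_m$.

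It follows that $d(X_i,X_j)\le r_i+r_j$ on each component. Apply Proposition \ref{4.1} on each component to the indices $i\le m$; a thrice punctured sphere requires no argument. We obtain a surface $Y$ and $\Lambda_iK_i$-q.c. maps $\hat g_i:X_i\to Y$ such that all the maps $\hat g_i\circ\hat f_i$ are homotopic. Lift the complex dilatation of $\hat g_i$ to $f_i(\Omega_m)$. Let $G_{i,m}$ be the q.c. map of $\Ch$ with this dilatation that fixes $0,1,\infty$. Then $K[G_{i,m}]\le\Lambda_iK_i$, and $G_{i,m}\circ f_i$ conjugates $\Gamma_m$ to a group of M\"obius transformations.

We claim that
\begin{equation}\label{agree}
G_{i,m}\circ f_i=G_{1,m}\circ f_1\quad\text{on }E_m .
\end{equation}
The argument is standard. The q.c. map $(\hat g_1\circ\hat f_1)^{-1}\circ\hat g_i\circ\hat f_i$ is homotopic to the identity of $R_m$. Each component has finite type, so a lift of this map to the universal covering has identity boundary values, and therefore moves points a bounded hyperbolic distance. Hence the map has a lift $\omega:\Omega_m\to\Omega_m$ that moves points a bounded hyperbolic distance.

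The hyperbolic metric of $\Omega_m$ dominates that of the complement of any three points of $E_m$. Thus $\omega(z)\to\zeta$ as $z\to\zeta\in E_m$, and $\omega$ extends by the identity to a homeomorphism of $\Ch$. This extension is q.c., because $\Rh$ and isolated points are removable. The maps $G_{1,m}\circ f_1\circ\omega$ and $G_{i,m}\circ f_i$ have the same complex dilatation and fix $0,1,\infty$. So they coincide, which proves \eqref{agree}.

Along a diagonal subsequence, $G_{i,m}$ converges uniformly on $\Ch$ to a $\Lambda_iK_i$-q.c. map $G_i$ for every $i$. Each $G_i\circ f_i$ conjugates $\Gamma$ to a group of M\"obius transformations. By \eqref{agree} and the density of $(x_m)$, all the maps $G_i\circ f_i$ agree on $\Rh$. As they preserve orientation, they map $\mathbb H$ onto the same Jordan domain $W$.

Let $\phi:W\to\mathbb H$ be a Riemann mapping. The maps $\phi\circ G_i\circ f_i$ are compatible self-maps of $\mathbb H$ with common boundary values $h$. Therefore
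\[
K(h,h_i)\le K[\phi\circ G_i|_{\mathbb H}]\le\Lambda_iK_i .\qedhere
\]
\end{proof}

\section{Sharpness of the constants}

\begin{proof}[Proof of Theorem \ref{1.2}]
Let $S$ be closed of genus $g$. Assume that the balls $B(X_i,r+\frac12\log\Lambda_i)$ have a common point whenever $r>0$ and $d(X_i,X_j)\le2r$ for all $i,j$. We shall deduce \eqref{sum}. Fix a base point $X_0\in T(S)$.

We first prove the following claim. \emph{Suppose that $\alpha_1,\dots,\alpha_n\in\MF$ satisfy $I(\alpha_i,\alpha_j)<1$ for all $i,j$, and $\sum_iI(\alpha_i,\beta)>0$ for all $\beta\ne0$. Then there is $Y\in T(S)$ with}
\begin{equation}\label{short}
\|\alpha_i\|_Y^2\le\Lambda_i,\qquad1\le i\le n .
\end{equation}

Suppose first that each $\alpha_i$ is uniquely ergodic. Let $X_i(r)$ be the Teichm\"uller geodesic through $X_0$ whose vertical foliation is a multiple of $\alpha_i$. By \eqref{stretch} we can parametrize it by arc length so that $\|\alpha_i\|_{X_i(r)}=e^{-r}$. The compact sets
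\[
C_i(r)=\{\beta:\|\beta\|_{X_i(r)}\le e^{-r}\}
\]
decrease as $r$ increases, by \eqref{MK}. Every $\beta\in C_i(r)$ satisfies $I(\alpha_i,\beta)\le e^{-2r}$, so $\bigcap_rC_i(r)=\{t\alpha_i:0\le t\le1\}$. By \eqref{dist},
\[
e^{d(X_i(r),X_j(r))-2r}=\max_{C_i(r)\times C_j(r)}I\longrightarrow I(\alpha_i,\alpha_j)<1\qquad(r\to\infty).
\]
(This limit is also a special case of a theorem of Miyachi \cite{Miy}.) For large $r$, our assumption gives $Y$ with $d(X_i(r),Y)\le r+\frac12\log\Lambda_i$ for all $i$. Then \eqref{short} follows from \eqref{MK}.

In general, take uniquely ergodic $\alpha_i^m\to\alpha_i$. For large $m$ the preceding argument gives $Y_m$ with $\|\alpha_i^m\|_{Y_m}^2\le\Lambda_i$. By compactness of $\{\|\beta\|_{X_0}=1\}$, there is $c>0$ such that for large $m$ and all $\beta$,
\[
c\|\beta\|_{X_0}\le\sum_iI(\alpha_i^m,\beta)\le\|\beta\|_{Y_m}\sum_i\Lambda_i^{1/2}.
\]
By \eqref{stretch}, the sequence $Y_m$ is bounded. Any limit point satisfies \eqref{short}, and the claim is proved.

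Now choose disjoint handles in $S$, one for each pair $\{i,j\}$ with $i\ne j$. In this handle take simple closed curves $\gamma_{ij}$ and $\gamma_{ji}$ that cross once. The surface $S'=S\setminus\bigcup_{j\ne1}\gamma_{1j}$ is connected, and $\gamma_{23}$ is nonseparating in it. Choose a pants decomposition $(\delta_l)$ of $S'$ with $I(\delta_l,\gamma_{23})>0$ for every $l$. One is obtained by applying a high power of a pseudo-Anosov map of $S'$ to any pants decomposition. For $0<\lambda<1$ put
\[
\alpha_1=\lambda\sum_{j\ne1}\gamma_{1j}+\varepsilon\sum_l\delta_l,\qquad
\alpha_i=\lambda\sum_{j\ne i}\gamma_{ij}\quad(i\ge2).
\]
For $i\ne j$ we have $I(\alpha_i,\alpha_j)=\lambda^2+O(\varepsilon)$, which is less than $1$ for small $\varepsilon>0$. The curves of $\alpha_1$ form a pants decomposition of $S$. So any $\beta$ with $I(\alpha_1,\beta)=0$ is a nonnegative combination of them, and each of them crosses some $\alpha_j$. Hence the claim applies and gives $Y$ satisfying \eqref{short}.

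The differential on $Y$ with horizontal foliation $\alpha_i$ has disjoint flat cylinders of height $\lambda$ with cores $\gamma_{ij}$. Their areas are at least $\lambda^2\|\gamma_{ij}\|_Y^2$, so
\[
\lambda^2\sum_{j\ne i}\|\gamma_{ij}\|_Y^2\le\Lambda_i .
\]
Also $\|\gamma_{ij}\|_Y\|\gamma_{ji}\|_Y\ge1$ by \eqref{MK}. With $w_i=(1+\Lambda_i)^{-1}$ we obtain
\[
\sum_i\Lambda_iw_i^2\ge\lambda^2\sum_{i<j}\big(w_i^2\|\gamma_{ij}\|_Y^2+w_j^2\|\gamma_{ji}\|_Y^2\big)\ge2\lambda^2\sum_{i<j}w_iw_j .
\]
Let $\lambda\to1$ in the two outer terms, and add $\sum w_i^2$ to both. This gives $\sum w_i\ge(\sum w_i)^2$, which is \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.3}]
For finitely many balls, apply Proposition \ref{4.1} with $w_i=1$ and $\Lambda_i=D$. The case of an arbitrary family follows because closed balls are compact.

For the lower bound, let $n\ge3$ be the largest integer with $n(n-1)/2\le g$. By Theorem \ref{1.2}, any admissible constant is at least $\frac12\log(n-1)$. Since $g<n(n+1)/2\le2(n-1)^2$, this is at least $\frac14\log(g/2)$.
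\end{proof}

\section{Simultaneous extension and convexity}

The case of three balls gives extensions that are nearly extremal for three boundary maps at once.

\begin{cor}\label{6.1}
For any $h_1,h_2,h_3\in\QS(\Gamma)$ there is $h\in\QS(\Gamma)$ with
\[
d(h_i,h)+d(h,h_j)\le d(h_i,h_j)+\log2\qquad(i\ne j).
\]
Moreover, the $h_i$ have compatible extensions $f_i$ with $K[f_i\circ f_j^{-1}]\le4K(h_i,h_j)$ for all $i,j$. If $h_3=\mathrm{id}$, we may take $f_3=\mathrm{id}$.
\end{cor}

\begin{proof}
The three equations $K_iK_j=K(h_i,h_j)$, $i\ne j$, have a positive solution, and $K_i\ge1$ by the triangle inequality. Theorem \ref{1.1} gives $h$ with $K(h,h_i)\le2K_i$, which is the first assertion.

Let $g_i$ be an extension of $h_i\circ h^{-1}$ that is compatible with $h\Gamma h^{-1}$ and has $K[g_i]\le2K_i$. Take any compatible extension $f_3$ of $h_3$, and put $f_i=g_i\circ g_3^{-1}\circ f_3$. Then $K[f_i\circ f_j^{-1}]=K[g_i\circ g_j^{-1}]\le4K_iK_j$ for $i\ne j$.
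\end{proof}

Next we return to the space $T_c(\mathbb R)$ of Liu and Shen. We use three facts about extremal mappings of $\mathbb D$ (see \cite{St,GL}). A \emph{Teichm\"uller mapping} is one with complex dilatation $k\overline\varphi/|\varphi|$, where $\varphi\ne0$ is holomorphic and integrable. We write $K_g$ for the pointwise dilatation of $g$.

(1) Every Teichm\"uller mapping is extremal for its boundary values.

(2) Suppose that a boundary map has extremal dilatation $L$, and has a q.c. extension $g$ with $K_g\le L'<L$ outside a compact set. Then it has a Teichm\"uller extension.

(3) If a Teichm\"uller mapping has dilatation $L$ and $\int_{\mathbb D}|\varphi|=1$, then $L\le\int_{\mathbb D}K_g|\varphi|$ for every q.c. map $g$ with the same boundary values.

\begin{cor}\label{6.2}
In Theorem \ref{1.1}, let $\Gamma$ be trivial and let the family consist of finitely many $h_i\in\operatorname{SS}_0(\mathbb R)$. Then for every $\varepsilon>0$ there is $h\in\operatorname{SS}_0(\mathbb R)$ with $K(h,h_i)\le(1+\varepsilon)\Lambda_iK_i$ for all $i$.
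\end{cor}

\begin{proof}
By \cite[Theorem 1.2]{LS}, the Cayley transform identifies $\operatorname{SS}_0(\mathbb R)$ with the strongly symmetric homeomorphisms of the unit circle that fix $1$. This class contains the real-analytic diffeomorphisms fixing $1$. Its members are symmetric, and so have asymptotically conformal extensions \cite{SW,GS}. We work in $\mathbb D$, and let $f_i$ be such an extension of $h_i$.

Let $h_0$ be given by Theorem \ref{1.1}, normalized to fix $1$. Put $M_i=K(h_0,h_i)$, numbered so that $M_1$ is the smallest. Choose an extension $f$ of $h_0$ with $K[f\circ f_1^{-1}]=M_1$. Let $u_m$ be the q.c. self-map of $\mathbb D$ that has complex dilatation $\mu_f\chi_{\{|z|<1-1/m\}}$ and agrees with $f$ at $1$ and at two other boundary points. Its boundary map $b_m$ is a real-analytic diffeomorphism by reflection, and $u_m\to f$ uniformly. It suffices to prove that
\[
\limsup_{m\to\infty}K(b_m,h_i)\le M_i\qquad\text{for each }i.
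\]

Suppose that along a subsequence $L_m=K(b_m,h_i)\to L>L'>M_i$. The maps $g_m=u_m\circ f_i^{-1}$ are uniformly q.c., and
\[
K_{g_m}\circ f_i\le M_1K_{f_1}K_{f_i}.
\]
So $K_{g_m}\le L'$ outside a compact set $E$ that does not depend on $m$. By (2), for large $m$ the map $b_m\circ h_i^{-1}$ has a Teichm\"uller extension, with a differential $\varphi_m$ of norm $1$. By (3), the integrals $\int_E|\varphi_m|$ are bounded below by a positive number. Hence a subsequence of $\varphi_m$ converges locally uniformly to an integrable $\varphi\ne0$.

The complex dilatations of the Teichm\"uller extensions then converge almost everywhere. So these extensions converge to a Teichm\"uller extension of $h_0\circ h_i^{-1}$ with dilatation $L$. By (1), $L=M_i$, a contradiction.
\end{proof}

The last corollary is obtained from Theorem \ref{1.3} by the usual passage to the injective hull (compare \cite{HHP}). By Rafi's example \cite{Ra}, the paths in (2) cannot in general be taken to be Teichm\"uller geodesics.

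\begin{cor}\label{6.3}
Let $D=6g-6+2p>0$.

(1) Every $1$-Lipschitz map from a subset of a metric space $M$ into $T_{g,p}$ extends to a map $\Psi:M\to T_{g,p}$ with $d(\Psi(x),\Psi(y))\le d_M(x,y)+\log D$.

(2) There are maps $\sigma_{XY}:[0,1]\to T_{g,p}$, not necessarily continuous, with $\sigma_{XY}(0)=X$ and $\sigma_{XY}(1)=Y$, such that
\begin{gather*}
\big|d(\sigma_{XY}(s),\sigma_{XY}(t))-|s-t|\,d(X,Y)\big|\le\log D,\\
d(\sigma_{XY}(t),\sigma_{X'Y'}(t))\le(1-t)\,d(X,X')+t\,d(Y,Y')+\log D,
\end{gather*}
and $d(\tau\sigma_{XY}(t),\sigma_{\tau X\,\tau Y}(t))\le\log D$ for every mapping class $\tau$.
\end{cor}

\begin{proof}
We use the following facts from \cite[Section 3]{La}. The injective hull $\mathcal E$ of $T_{g,p}$ consists of the functions $u$ on $T_{g,p}$ satisfying
\[
u(X)=\sup_Y\big(d(X,Y)-u(Y)\big),
\]
with the uniform distance. The map $X\mapsto d(X,\cdot)$ embeds $T_{g,p}$ isometrically in $\mathcal E$, the distance from $u$ to $X$ equals $u(X)$, and isometries of $T_{g,p}$ extend to $\mathcal E$. Both (1) and (2) hold for the target $\mathcal E$ with $0$ in place of $\log D$; for (2), see \cite[Proposition 3.8]{La}.

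Each $u\in\mathcal E$ satisfies $d(X,Y)\le u(X)+u(Y)$. By Theorem \ref{1.3} there is a point $\pi(u)\in T_{g,p}$ with
\[
d(\pi(u),Y)\le u(Y)+\tfrac12\log D\qquad\text{for all }Y.
\]
Thus $u(\pi(u))\le\frac12\log D$, that is, $\pi$ moves points by at most $\frac12\log D$. We may take $\pi$ to be the identity on $T_{g,p}$. Composing the extensions and the geodesics of $\mathcal E$ with $\pi$ proves both statements.
\end{proof}

Two quantitative questions remain open. Theorem \ref{1.3} shows that the best constant for $T_{g,0}$ has order $\log g$, but leaves the coefficient between $\frac14$ and $\frac12$. Also, Theorem \ref{1.2} shows that \eqref{sum} is sharp for closed surfaces of large genus, and hence for the class of all Fuchsian groups, but it does not determine the best condition for the trivial group alone.

\end{document}
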